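\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cD}{\mathcal D}
\newcommand{\wt}{\widetilde}

\title{Exotic diffeomorphisms of nonpositively curved 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed spin $4$-manifold of nonpositive sectional curvature
admits an exotic diffeomorphism. In particular, exotic diffeomorphisms exist on
closed hyperbolic $4$-manifolds, whose Seiberg--Witten invariants are expected
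to vanish. When the signature is zero, all homotopy groups of the diffeomorphism
group of the $4$-ball inject into those of the manifold. The proof rests on a
result valid for every closed spin $4$-manifold: the exotic diffeomorphism of
Kang, Park and Taniguchi, implanted in a small ball, cannot be undone by a
$C^0$-small smooth isotopy.
\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism of a smooth $4$-manifold is \emph{exotic} when a topological
isotopy joins it to the identity but no smooth isotopy does. Beginning with the
work of Ruberman \cite{Ru}, most examples have been detected by gauge theory on
the manifold in question. Kang, Park and Taniguchi recently found one on $S^4$.
From the families Bauer--Furuta invariant of Lin and Mukherjee \cite{LM}, they
obtain a homomorphism $\pi_0\Diff^+(S^4)\to\Z_2$, and they show that it is
nonzero on a certain involution
\cite[Theorem~2.7 and the proof of Theorem~1.1]{KPT}. Since
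$\pi_0\Diff^+(S^4)\cong\pi_0\Diff_\partial(D^4)$, this gives a diffeomorphism
\[
f_0\in\Diff_\partial(D^4)
\]
whose class in the abelian group $\pi_0\Diff_\partial(D^4)$ has order two and is
not divisible by two. We use no other result from gauge theory.

For any connected oriented $4$-manifold $M$, extension by the identity from an
embedded ball defines homomorphisms
\[
i_M\colon\pi_k\Diff_\partial(D^4)\longrightarrow\pi_k\Diff(M).
\]
By the Alexander trick, their images are topologically trivial. Thus $f_0$ is a
candidate for an exotic diffeomorphism of every $4$-manifold. It is exotic on
$\mathbb F_2$-homology spheres and on homotopy $K3$ surfaces \cite{KPT}, where
the proof needs the Bauer--Furuta invariant of $M$ to be nontrivial. It is not
exotic on $\#^n(S^2\times S^2)$ for large $n$ \cite{Qu,GGHKP}. We show that it
survives for a geometric reason on a large class of aspherical manifolds.

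\begin{thm}\label{thm:main}
Let $M$ be a closed connected spin $4$-manifold of one of the following kinds:
\begin{itemize}
\item $M$ admits a Riemannian metric of nonpositive sectional curvature;
\item $M$ is a surface bundle over a surface, with base and fiber of genus at
least two.
\end{itemize}
Then $M$ admits an exotic diffeomorphism, namely the extension of $f_0$.
\end{thm}

Exotic diffeomorphisms of some closed aspherical $4$-manifolds were constructed
by Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz \cite{KLMM}. The recent work
\cite{T4} on symplectic forms, which exploits the periodic structure of the
torus, implies that $f_0$ is exotic on $T^4$. To our knowledge, no exotic
diffeomorphism of a closed hyperbolic $4$-manifold was known. The mapping classes
that Budney and Gabai found on these manifolds are nontrivial already in the
topological category \cite{BG}. LeBrun conjectured that the Seiberg--Witten
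invariants of hyperbolic $4$-manifolds vanish \cite{Le}, and Agol and Lin
verified this in examples \cite{AL}.

Theorem~\ref{thm:main} follows from a statement about all diffeomorphisms of the
ball and all homotopy groups. Recall that the signature $\sigma(M)$ of a closed
spin $4$-manifold is a multiple of $16$.

\begin{thm}\label{thm:inj}
Let $M$ be as in Theorem~\ref{thm:main}, and let $k\geq0$. Then
\[
\ker i_M\subset\tfrac{3\sigma(M)}{4}\cdot\pi_k\Diff_\partial(D^4).
\]
In particular, $i_M$ is injective for every $k$ if $\sigma(M)=0$.
\end{thm}

\begin{cor}\label{cor:hyp}
Let $M$ be a closed connected oriented hyperbolic $4$-manifold.
\begin{itemize}
\item If $M$ is spin, then $i_M$ is injective for every $k$, and $M$ admits an
exotic diffeomorphism.
\item In general, $i_M\otimes\Q$ is injective for every $k$, and some finite
cover of $M$ admits an exotic diffeomorphism.
\end{itemize}
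\end{cor}

The first assertion applies, for instance, to the Davis manifold, which is spin
\cite{RT}. By the second, Watanabe's classes in
$\pi_k\Diff_\partial(D^4)\otimes\Q$ \cite{Wa} give topologically trivial families
of infinite order on every closed oriented hyperbolic $4$-manifold.

In high dimensions, diffeomorphisms supported in a ball were shown to survive on
tori by Hatcher and Hsiang--Sharpe \cite{Ha,HS}, and on certain hyperbolic
manifolds by Farrell and Jones \cite{FJ}. There they correspond to exotic
spheres, and are detected by surgery and smoothing theory. No such argument
applies to $f_0$, because there is no exotic $5$-sphere.

Curvature enters our proof only to make a given isotopy look small. The
obstruction itself exists on every spin manifold, including those on which $f_0$
is smoothly isotopic to the identity.

\begin{thm}\label{thm:small}
For every closed connected Riemannian spin $4$-manifold $X$, there is a
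$\delta>0$ with the following property. If $f_0$ is implanted in a ball of radius
$\delta$, then every smooth isotopy from it to the identity contains a
diffeomorphism that moves some point by more than $\delta$.
\end{thm}

We outline the proof for a nonpositively curved $M$. Suppose that a
diffeomorphism $F$ of the ball becomes isotopic to the identity on $M$. We lift
the isotopy to the universal cover and read it in the exponential chart centered
at each point. After the metric is scaled down, this gives a family, parametrized
by $M\times[0,1]$, of embeddings of a very large ball in $\R^4$ that move points
by at most $1$. In the final member of this family, $F$ drifts through $\R^4$ in
all four directions as the center of the chart varies. We recover the class of
$F$ from this motion by wrapping the embeddings up to diffeomorphisms of $T^4$
and then taking a flux across four walls.

For a spin manifold, the top cell splits off after two suspensions. It follows
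that the class of $F$ equals a correction term, which measures the failure of a
framing of the punctured manifold to extend. This term is linear in the Euler
characteristic and the signature. The Euler characteristic of a hyperbolic
$4$-manifold is positive, so it is essential to show that its coefficient is
zero. We do this by transplanting the wrapped isotopy to $S^4$, where no
nontrivial diffeomorphism of the ball can be undone.

Several of these ideas come from high-dimensional topology. The use of all
exponential charts at once is the descent argument familiar from proofs of the
Novikov conjecture \cite{FH,FW}. Wrapping is a form of the furling trick of
\v{C}ernavski\u{\i}, Edwards and Siebenmann; see \cite{EK,Si}. The flux is
modeled on the delooping of bounded automorphism groups by Anderson--Hsiang and
Weiss--Williams \cite{AH,WW}. We give direct proofs of the versions that we need.

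\subsection*{Questions}
The spin condition is used to frame the punctured manifold and to split off the
top cell. We do not know whether it is necessary.

\begin{question}
Is $f_0$ exotic on every closed oriented aspherical $4$-manifold? Does
Theorem~\ref{thm:small} hold for $\mathbb CP^2$?
\end{question}

Our method cannot shrink an isotopy of a simply connected manifold. It therefore
leaves open the question, raised in \cite{KPT}, of whether $\mathbb CP^2$ and
$S^2\times S^2$ admit exotic diffeomorphisms. Nor does it produce new classes in
$\pi_0\Diff^+(S^4)$.

\subsection*{Organization}
Section~\ref{sec:flux} constructs the wrapping map and the flux.
Section~\ref{sec:small} obstructs small isotopies of spin $4$-manifolds.
Section~\ref{sec:proofs} deduces the results stated above.

\subsection*{Notation}
We write $B(r)$ for the closed ball of radius $r$ about $0$ in $\R^4$, and $T_v$
for translation by $v$. The standard basis is $\varepsilon_1,\dots,\varepsilon_4$.
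For a map $g$ from a subset of $\R^4$ to $\R^4$, its \emph{displacement} is
$\|g\|=\sup|g(x)-x|$, and its rescaling by $\lambda>0$ is
$g^\lambda(x)=\lambda g(x/\lambda)$. Thus $\|g^\lambda\|=\lambda\|g\|$. Let
$E(r)$ be the space of smooth embeddings $B(r)\to\R^4$ of displacement at most
$1$. It has the $C^\infty$ topology, is based at the inclusion, and carries the
conjugation action of $SO(4)$. We fix
\[
L=10^4,\qquad r_0=10^5,\qquad r_1=10^9.
\]
The group $\cD$ of compactly supported diffeomorphisms of $\R^4$ has the same
homotopy groups as $\Diff_\partial(D^4)$.

We fix $k\geq0$ and treat $\pi_k$ by the following convention. From
Subsection~\ref{sub:recover} on, each diffeomorphism, isotopy and section depends
on a further parameter in $[0,1]^k$, and is trivial when that parameter lies on
the boundary. We omit the parameter from the notation. Thus $F\in\cD$ has a class
$[F]\in\pi_k\cD$, and a loop in $E(r)$ has a class in $\pi_{k+1}E(r)$. For
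Theorems~\ref{thm:main} and~\ref{thm:small} one may take $k=0$, so that there is
no parameter.

\section{Wrapping and flux}\label{sec:flux}

For $0\leq j\leq4$, let $G_j$ be the group of diffeomorphisms of $\R^4$ that
commute with $T_{L\varepsilon_1},\dots,T_{L\varepsilon_j}$ and whose support is
compact modulo these translations. A compact family in $G_j$ is understood to
have a common such support. It then has bounded displacement, and it can be
smoothed in the parameters in the usual way. We have $G_0=\cD$, and we write
$G=G_4$.

\subsection{Wrapping}
Choose a diffeomorphism $q$ of $\R$ with $q'\geq1$ such that $q(s)=s-L$ for
$s\leq L/3$ and $q(s)=s$ for $s\geq2L/3$. Fix $j$, put $T=T_{L\varepsilon_j}$,
and let $Q$ be the diffeomorphism of $\R^4$ that applies $q$ to the coordinate
$x_j$. For a diffeomorphism $g$ of $\R^4$ with $\|g\|\leq C\leq100$, set
\[
\beta(g)=g\circ(Q^{-1}g^{-1}Q)\circ(TgT^{-1}).
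\]
Since $Q^{-1}$ is $1$-Lipschitz, each factor has displacement at most $C$. On
$\{x_j\leq L/4\}$ the last two factors cancel, so $\beta(g)=g$ there. On
$\{x_j\geq3L/4\}$ the first two cancel, so $\beta(g)=TgT^{-1}$ there. Hence there
is a unique smooth map $w_j(g)\colon\R^4\to\R^4$ that commutes with $T$ and
agrees with $\beta(g)$ on $\{-L/4\leq x_j\leq5L/4\}$. It is a local
diffeomorphism of bounded displacement, and therefore a diffeomorphism. The
formula gives the following properties.
\begin{enumerate}
\item[(W1)] We have $w_j(\id)=\id$ and $\|w_j(g)\|\leq3\|g\|$. Moreover,
$w_j(g)=g$ on $\{|x_j|\leq L/4\}$.
\item[(W2)] If $v\perp\varepsilon_j$, then $w_j(T_vgT_{-v})=T_vw_j(g)T_{-v}$.
\item[(W3)] The value of $w_j(g)$ at $x$ depends only on the restriction of $g$
to the set of $y$ with $|y_j|\leq2L$ and $|y_i-x_i|\leq3C$ for $i\neq j$.
\end{enumerate}
In particular, $w_j(g)\in G_j$ whenever $g\in G_{j-1}$.

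\begin{lem}\label{lem:W}
The formula $W=w_4w_3w_2w_1$ defines a based continuous map
$W\colon E(r_0)\to G$. It satisfies $\|W(g)\|\leq81\|g\|$, and $W(g)=g$ on
$B(L/4)$.
\end{lem}

\begin{proof}
Let $g$ be an embedding with $\|g\|\leq C$. By Brouwer's fixed point theorem, its
image contains every point whose closed $C$-neighborhood lies in the domain.
Suppose that $g$ is defined on $\R^{j-1}\times[-a,a]^{5-j}$, where $a\geq2L$.
The formula for $w_j(g)$ then makes sense on $\R^j\times[-a+3C,a-3C]^{4-j}$, and
(W1)--(W3) still hold. The result is injective. Indeed, two points with the same
image are at distance at most $6C$, so a power of $T$ carries both into the slab
on which $w_j(g)=\beta(g)$.

Now start with the cube $[-5L,5L]^4\subset B(r_0)$, and apply this for
$j=1,2,3,4$ with $C=1,3,9,27$. The outcome is a periodic embedding of $\R^4$ of
bounded displacement, that is, an element of $G$. It depends continuously on $g$,
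and the last two assertions follow from (W1).
\end{proof}

\subsection{Flux across a wall}
Fix $j\geq1$ and a smooth function $\chi$ of $x_j$ that is $0$ for $x_j\leq0$ and
$1$ for $x_j\geq1$. Let $g_t$, $0\leq t\leq1$, be a smooth loop in $G_j$ based at
the identity. Let $X_t$ be its generating vector field, and let $C$ bound its
displacement. The field $\chi X_t$ is bounded, so it has a flow $\hat g_t$. This
flow is the identity on $\{x_j\leq0\}$ and agrees with $g_t$ on
$\{x_j\geq1+C\}$. Therefore $\hat g_1$ is supported in the slab
$\{0\leq x_j\leq1+C\}$ and belongs to $G_{j-1}$.

The construction applies to compact smooth families of loops, and it takes
concatenation to composition. It thus defines homomorphisms
\[
\Phi_j\colon\pi_{n+1}G_j\longrightarrow\pi_nG_{j-1}\qquad(n\geq0).
\]

For $F\in G_{j-1}$ with $\|F\|\leq27$, put
\[
F_s=T_{s\varepsilon_j}FT_{-s\varepsilon_j},\qquad
(S_jF)(s)=w_j(F_s)\in G_j\qquad(s\in\R).
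\]
By (W3), $(S_jF)(s)$ is the identity when $|s|$ is large. We regard $S_jF$ as a
loop in $G_j$.

\begin{lem}\label{lem:onestep}
Let $F\colon S^n\to G_{j-1}$ be a based smooth family of displacement at most
$27$. Then $\Phi_j[S_jF]=[F]^{-1}$.
\end{lem}

\begin{proof}
Put $g_s=(S_jF)(s)$ and $C=81$. Let $s$ run over $[-A,A]$, where $A$ is so large
that $g_{\pm A}=\id$, that $F_{-A}$ is supported in $\{x_j<0\}$, and that $F_A$
is supported in $\{x_j>1+C\}$. Let $X_s$ and $Y_s$ be the vector fields
generating $g_s$ and $F_s$. By (W1), they agree on $\{|x_j|\leq L/4-C\}$.

Let $\hat g_s$ and $\hat F_s$ be the flows of $\chi X_s$ and $\chi Y_s$ that
start from the identity at $s=-A$. Both are the identity on $\{x_j\leq0\}$. On
$\{x_j\geq1+C\}$ they equal $g_s$ and $F_s$, respectively. Hence both carry the
slab $\{0\leq x_j\leq1+C\}$ into $\{0\leq x_j\leq1+2C\}$, where the two vector
fields coincide. So the flows agree on this slab, and
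\[
\hat F_A=F_A\circ\hat g_A .
\]
The path $\hat F_s$ is a nullhomotopy of $\hat F_A$ in $G_{j-1}$, and $F_A$ is
homotopic to $F$. Since $\hat g_A$ represents $\Phi_j[S_jF]$, this proves the
lemma.
\end{proof}

\subsection{Recovering a diffeomorphism from its translates}\label{sub:recover}
For $F\in\cD$ with $\|F\|\leq1$, define
\[
\tau F\colon\R^4\longrightarrow E(r),\qquad v\longmapsto T_vFT_{-v}|_{B(r)}.
\]
This map is constant at the base point outside a compact set. For $r=r_0$ we
therefore obtain a class $[W\circ\tau F]\in\pi_{k+4}G$. Put
\[
\Phi=\Phi_1\Phi_2\Phi_3\Phi_4\colon\pi_{k+4}G\longrightarrow\pi_k\cD .
\]

\begin{prop}\label{prop:recover}
We have $\Phi[W\circ\tau F]=\pm[F]$.
\end{prop}

\begin{proof}
By (W2), each $w_j$ commutes with translation in the other three directions.
Hence $W\circ\tau F=S_4S_3S_2S_1F$. The families to which $S_1,\dots,S_4$ are
applied have displacement at most $1$, $3$, $9$ and $27$. Now apply
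Lemma~\ref{lem:onestep} four times.
\end{proof}

The sign depends on how the parameters are ordered, and plays no role below.

\section{Small isotopies of spin 4-manifolds}\label{sec:small}

In this section, $N$ is a closed connected spin $4$-manifold with universal
cover $\wt N$.

\subsection{Reading a diffeomorphism in all charts}

\begin{defn}
A \emph{system of charts} on $N$ consists of a Euclidean metric on $TN$ and a
smooth family of maps $e_x\colon T_xN\to N$, for $x\in N$, with $e_x(0)=x$ and
$d_0e_x=\id$. We require the lifts $\tilde e_x\colon T_xN\to\wt N$ to be
embeddings on the ball of radius $r_1+2$.

A diffeomorphism $h$ of $\wt N$ is \emph{small} if it commutes with the deck
transformations and, for each $x$, there is an embedding $h_x$ of the ball of
radius $r_1$ into $T_xN$ such that
\[
h\circ\tilde e_x=\tilde e_x\circ h_x,\qquad\|h_x\|\leq1 .
\]
\end{defn}

Fix a system of charts. Let $E_N\to N$ be the bundle with fiber $E(r_1)$
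associated with the oriented orthonormal frame bundle. The embedding $h_x$ does
not depend on the choice of lift $\tilde e_x$. Thus a small diffeomorphism $h$
defines a section $x\mapsto h_x$ of $E_N$, and an isotopy through small
diffeomorphisms defines a homotopy of sections. The identity defines the
\emph{trivial section}.

Choose an orientation-preserving embedding $\varphi\colon\R^4\to N$ such that
$d_0\varphi$ is an isometry, and put
\[
p=\varphi(0),\qquad D=\varphi(B(1)),\qquad
N^\circ=N\smallsetminus\operatorname{int}D .
\]
Choose an orthonormal frame over $D$ that equals $d_0\varphi$ at $p$, and use it
to trivialize $E_N$ over $D$. For $F\in\cD$, let $\wt F$ be the lift of
$\varphi F\varphi^{-1}$ that is the identity outside the preimage of
$\varphi(\R^4)$. If $\|F\|\leq1$, let $s_F$ be the section that is trivial over
$N^\circ$ and satisfies
\[
s_F(\varphi(y))=\tau F\Bigl(\frac{-y}{1-|y|}\Bigr)\qquad(|y|<1).
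\]

\begin{lem}\label{lem:concentrate}
There is a $\rho\in(0,1/2)$ with the following property. If $F$ is supported in
$B(\rho)$, then $\wt F$ is small and its section is homotopic to $s_F$. The
homotopy is constant at each $x\in N^\circ$ for which $e_x$ maps the ball of
radius $r_1$ into $N^\circ$.
\end{lem}

\begin{proof}
We shrink $F$ and magnify the charts by the same factor. For $0<\mu\leq1$, set
\[
a_\mu(x)(z)=\mu^{-1}\,\tilde e_x^{-1}\,\wt{F^\mu}\,\tilde e_x(\mu z)
\qquad(|z|\leq r_1).
\]
The diffeomorphism $\wt{F^\mu}$ moves points by $O(\mu\rho)$. Since $N$ is
compact, the maps $\tilde e_x^{-1}$ are Lipschitz near the image of the ball of
radius $r_1$, uniformly in $x$. Hence $\|a_\mu(x)\|=O(\rho)$, uniformly in $x$,
$\mu$ and $F$. For small $\rho$, each $a_\mu$ is therefore a section of $E_N$,
and $a_1$ is the section of $\wt F$.

For $|y|\leq1$, put
\[
v_\mu(y)=\frac{y}{1-(1-\mu)|y|}.
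\]
Then $\mu v_\mu$ is a homeomorphism of $B(1)$ that fixes the boundary, and it is
the identity for $\mu=1$. Define a section $s_\mu$ to be $a_\mu$ over $N^\circ$,
and over $D$ set
\[
s_\mu(\varphi(y))=a_\mu\bigl(\varphi(\mu v_\mu(y))\bigr).
\]
We have $s_1=a_1$. It remains to check that $s_0=s_F$ extends this family
continuously to $\mu=0$.

There is a constant $K$ such that $a_\mu(x)$ is the inclusion whenever the
distance from $x$ to $p$ exceeds $K\mu$. Also $|v_\mu(y)|\to\infty$ as $\mu\to0$
and $|y|\to1$. This proves continuity at the points of $N^\circ$. Suppose next
that $\mu\to0$ and $v\to v_0\in\R^4$. Since $d_0e_x=\id$, the maps
\[
z\longmapsto\mu^{-1}\varphi^{-1}e_{\varphi(\mu v)}(\mu z)
\]
converge to $T_{v_0}$ in $C^\infty$ on compact sets. For small $\mu$, the
embedding $a_\mu(\varphi(\mu v))$ is the conjugate of $F$ by this map. It
therefore converges to $T_{-v_0}FT_{v_0}=\tau F(-v_0)$. This proves continuity at
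the interior points of $D$. The last assertion is clear from the formula for
$a_\mu$.
\end{proof}

\subsection{The top cell}
Let $\iota\colon S^3=\partial D\to N^\circ$ be the inclusion. It is classical
that $\iota$ is stably nullhomotopic. We need two suspensions to suffice.

\begin{lem}\label{lem:split}
The map $\Sigma^2\iota\colon S^5\to\Sigma^2N^\circ$ is nullhomotopic.
\end{lem}

\begin{proof}
Since $N$ is spin, its stable normal bundle is trivial over $N^\circ$. It is
thus pulled back from a bundle over $S^4$ with $p_1=-3\sigma(N)$. By Rokhlin's
theorem this number is divisible by $48$, so the bundle is divisible by $24$ in
$\pi_4BO$ and is fiber homotopically trivial. The Pontryagin--Thom collapse then
gives a map $S^{n+4}\to\Sigma^nN$ of degree one for large $n$. Hence $\iota$ is
stably nullhomotopic.

Put $K=\Sigma^2N^\circ$. This space is $2$-connected, so $\pi_6(\Sigma K)$ is in
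the stable range and $\Sigma^3\iota=0$. By the EHP sequence
\cite[Chapter~XII]{Wh}, the kernel of $\pi_5K\to\pi_6(\Sigma K)$ is generated by
Whitehead products of elements of $A=\pi_3K\cong H_1(N)$. Write $A$ as a direct
sum of cyclic groups with generators $a_i$. We have $[a_i,a_i]=0$ because $S^3$
is a group. Therefore
\[
\Sigma^2\iota=\sum_{i<j}n_{ij}[a_i,a_j]
\]
for some integers $n_{ij}$.

Write $K=\Sigma Z$ with $Z=\Sigma N^\circ$, and consider the James--Hopf
invariant
\[
H\colon\pi_5(\Sigma Z)\longrightarrow\pi_5(\Sigma Z\wedge Z)\cong A\otimes A .
\]
It vanishes on suspensions, and it sends $[a_i,a_j]$ to
$\pm(a_i\otimes a_j-a_j\otimes a_i)$. Hence $n_{ij}\,a_i\otimes a_j=0$ for all
$i<j$. The Whitehead product is bilinear, so $n_{ij}[a_i,a_j]=0$ as well.
\end{proof}

\subsection{The framing term}
Choose an oriented orthonormal frame over $N^\circ$. Comparing it with the frame
over $D$ gives a clutching function $c_N\colon S^3\to SO(4)$. We may assume that
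$c_N(y_0)=1$ at a base point $y_0\in S^3$.

Oriented $4$-plane bundles over $S^4$ are classified by their Euler and
Pontryagin numbers, and the pairs that occur are generated by $(2,0)$ and
$(0,4)$. The first generator is $c_{S^4}$. We call the second $c'$. The class
$c_N$ has invariants $(\chi(N),3\sigma(N))$, where $\chi(N)$ is the Euler
characteristic. Hence
\begin{equation}\label{eq:clutch}
c_N=\frac{\chi(N)}{2}\,c_{S^4}+\frac{3\sigma(N)}{4}\,c'\quad\text{in }\pi_3SO(4).
\end{equation}
Both coefficients are integers because $N$ is spin.

The space $\Omega^{k+1}G$ is a topological group. A map
$\gamma\colon S^3\to\Omega^{k+1}G$ therefore has a class
$\langle\gamma\rangle\in\pi_{k+4}G$, represented by
$y\mapsto\gamma(y)\gamma(y_0)^{-1}$. This class depends only on the free homotopy
class of $\gamma$. For $u\in\Omega^{k+1}E(r_1)$, define a homomorphism
\[
\Lambda_u\colon\pi_3SO(4)\longrightarrow\pi_k\cD,\qquad
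\Lambda_u(c)=\Phi\bigl\langle y\mapsto W(c(y)\cdot u)\bigr\rangle .
\]
Here and below we restrict embeddings to $B(r_0)$ before applying $W$. Thus
$\Lambda_u$ depends only on the image of $u$ in $\pi_{k+1}E(r_0)$. It does not
refer to the manifold $N$.

\begin{prop}\label{prop:framing}
Let $F\in\cD$ satisfy $\|F\|\leq1$. Suppose that there is a homotopy from the
trivial section of $E_N$ to $s_F$. Let $u$ be the loop obtained by evaluating
this homotopy at a point of $N^\circ$. Then
\[
[F]=\pm\Lambda_u(c_N).
\]
\end{prop}

\begin{proof}
In the frame over $N^\circ$, the homotopy is a map
$U\colon N^\circ\to\Omega^{k+1}E(r_1)$. Since $N^\circ$ and $SO(4)$ are
connected, we may assume that $u=U(y_0)$.

Now read the homotopy in the frame over $D$ and apply $W$. We obtain a map
$H\colon D\times[0,1]\to G$. It is trivial on $D\times\{0\}$, and on
$D\times\{1\}$ it is a reparametrization of $W\circ\tau F$. On
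$\partial D\times[0,1]$ it is the family of loops
\[
\gamma(y)=W\bigl(c_N(y)\cdot U(y)\bigr).
\]
Replace $H(y,t)$ by $H(y,t)H(y_0,t)^{-1}$. This does not change the two ends, and
it turns the side into a representative of $\langle\gamma\rangle$. The
restriction to the whole boundary is nullhomotopic, so
$\langle\gamma\rangle=\pm[W\circ\tau F]$. By Proposition~\ref{prop:recover},
\[
\Phi\langle\gamma\rangle=\pm[F].
\]

The map $\gamma$ is the restriction to the diagonal of
\[
S^3\times S^3\longrightarrow\Omega^{k+1}G,\qquad
(y,y')\longmapsto W\bigl(c_N(y)\cdot U(y')\bigr).
\]
In $\pi_3(S^3\times S^3)$, the diagonal is the sum of the two factors. Hence
\[
\langle\gamma\rangle
=\bigl\langle y\mapsto W(c_N(y)\cdot u)\bigr\rangle
+\langle W\circ U\circ\iota\rangle .
\]
The space $\Omega^{k+1}G$ is weakly equivalent to $\Omega^2(\Omega^kBG)$. After
translating $W\circ U$ to be based, the last term is therefore adjoint to a map
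that factors through $\Sigma^2\iota$. It vanishes by Lemma~\ref{lem:split}.
Applying $\Phi$ finishes the proof.
\end{proof}

\subsection{Comparison with the 4-sphere}
We now show that the Euler characteristic does not contribute.

\begin{prop}\label{prop:sphere}
For every $u\in\Omega^{k+1}E(r_1)$, we have $\Lambda_u(c_{S^4})=0$.
\end{prop}

\begin{proof}
We first replace $u$ by a periodic loop with very small period. For
$10^{-4}\leq\lambda\leq1$, the rescaled loop $u^\lambda$ restricts to a loop in
$E(r_0)$. Put $g=W(u^{10^{-4}})$, which is a loop in $G$. By Lemma~\ref{lem:W},
\[
\|g\|\leq81\cdot10^{-4},\qquad
g^{100}=u^{1/100}\quad\text{on }B(25L)\supset B(r_0).
\]
The loops $g^\lambda$ with $0<\lambda\leq100$ have displacement less than $1$.
Hence they all represent the image of $u$ in $\pi_{k+1}E(r_0)$. Replace $g$ by a
homotopic loop $g_t$ in $G$ that is smooth in all parameters. The homotopy has
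bounded displacement, so $g^\lambda$ still represents the image of $u$ for all
sufficiently small $\lambda$.

Write $S^4=\R^4\cup\{p\}$. Choose a Riemannian metric on $S^4$ that is Euclidean
on $B(r_1+2)$ and has injectivity radius greater than $r_1+2$. To find one, start
with any metric that is Euclidean near $0$, and scale up both the metric and the
coordinates. Its exponential maps form a system of charts. Choose $\varphi$
centered at $p$, with image disjoint from $B(r_1+2)$, and let $\rho$ be given by
Lemma~\ref{lem:concentrate}.

Let $P\subset\R^4$ be the complement of the interior of $\varphi(B(\rho))$ in
$S^4$. Choose a compactly supported smooth function $\theta$ on $\R^4$ that
equals $1$ near the compact set $P$. The vector field $X_t^\lambda$ generating
$g_t^\lambda$ has norm $O(\lambda)$. Let $h_t$ be the flow of
$\theta X_t^\lambda$, regarded as an isotopy of $S^4$. If $\lambda$ is small
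enough, then every $h_t$ is small and agrees with $g_t^\lambda$ on $P$. Since
$g_1=\id$, it follows that $h_1=\varphi F\varphi^{-1}$ for some $F$ supported in
$B(\rho)$.

Follow the sections of the $h_t$ by the homotopy of Lemma~\ref{lem:concentrate}.
This is a homotopy from the trivial section to $s_F$. Its value at $0\in\R^4$ is
the loop $g^\lambda$, followed by a constant loop. Proposition~\ref{prop:framing}
gives
\[
[F]=\pm\Lambda_u(c_{S^4}).
\]
On the other hand, the isotopy $h_t$ shows that $i_{S^4}[F]=0$. The map $i_{S^4}$
is injective, because the isometries of the round sphere split the fibration
\[
\Diff_\partial(D^4)\longrightarrow\Diff(S^4)\longrightarrow
\mathrm{Emb}(D^4,S^4)\simeq O(5).
\]
Therefore $[F]=0$.
\end{proof}

By an \emph{open ball} in $N$ we mean the image $V$ of an orientation-preserving
embedding of $\R^4$. A diffeomorphism $f$ with compact support in $V$ has a class
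$[f]\in\pi_k\cD$. It also has a \emph{canonical lift} $\tilde f$, which is the
identity outside the preimage of $V$.

\begin{thm}\label{thm:controlled}
Let $N$ be a closed connected spin $4$-manifold with a system of charts. Let
$V\subset N$ be an open ball such that the canonical lift of every diffeomorphism
with compact support in $V$ is small. Suppose that $f$ has compact support in
$V$, and that $\tilde f$ is isotopic to the identity through small
diffeomorphisms. Then
\[
[f]\in\tfrac{3\sigma(N)}{4}\cdot\pi_k\cD .
\]
\end{thm}

\begin{proof}
Choose $\varphi$ with image in $V$, and let $\rho$ be as in
Lemma~\ref{lem:concentrate}. By an isotopy with compact support in $V$, we may
deform $f$ to $\varphi F\varphi^{-1}$, where $F$ is supported in $B(\rho)$ and
$[F]=[f]$. The canonical lift of this isotopy is small. Hence the section of
$\wt F$ is homotopic to the trivial section, and by Lemma~\ref{lem:concentrate}
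so is $s_F$. Proposition~\ref{prop:framing}, equation \eqref{eq:clutch} and
Proposition~\ref{prop:sphere} now give
\[
\pm[F]=\Lambda_u(c_N)
=\frac{\chi(N)}{2}\Lambda_u(c_{S^4})+\frac{3\sigma(N)}{4}\Lambda_u(c')
=\frac{3\sigma(N)}{4}\Lambda_u(c').\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Arbitrary spin 4-manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
The statement is unaffected by scaling the metric, so we may assume that the
injectivity radius of $X$ exceeds $r_1+2$. The exponential maps then form a
system of charts. For small $\delta$, a diffeomorphism that moves points by at
most $2\delta$ has a unique lift with the same property. This lift is small and
depends continuously on the diffeomorphism. If the diffeomorphism is supported in
a ball of radius $\delta$, it is the canonical lift.

An isotopy contradicting the theorem would thus satisfy the hypotheses of
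Theorem~\ref{thm:controlled}, with $k=0$. Since $3\sigma(X)/4$ is even, $[f_0]$
would be divisible by two. This is false.
\end{proof}

\subsection{Aspherical 4-manifolds}
Let $M$ be as in Theorem~\ref{thm:main}. In the first case, give it a metric of
nonpositive curvature. In the second, write $\pi\colon M\to S$ for the bundle.
Choose a hyperbolic metric on $S$, a smooth family of hyperbolic metrics on the
fibers, and a horizontal distribution. Together these give a metric on $M$ for
which $\pi$ is a Riemannian submersion.

\begin{lem}\label{lem:charts}
For every $C>0$, there is a system of charts on $M$ with the following property.
Every diffeomorphism of $\wt M$ that commutes with the deck transformations and
moves points by at most $C$ is small.
\end{lem}

\begin{proof}
If $M$ is nonpositively curved, take $e_x=\exp_x$, and divide the Riemannian norm
on $TM$ by $C$. By the Cartan--Hadamard theorem, $\tilde e_x$ is a diffeomorphism
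whose inverse is $1$-Lipschitz for the original norm. The lemma follows in this
case.

For a surface bundle, write a vector in $T_xM$ as $(v,w)$, with $v$ horizontal
and $w$ vertical. Exponentiate $w$ in the fiber through $x$, and transport the
resulting point horizontally along the geodesic $t\mapsto\exp(t\,d\pi(v))$,
$0\leq t\leq1$. Call the endpoint $e_x(v,w)$. Then $d_0e_x=\id$, and $\tilde e_x$
is a diffeomorphism onto $\wt M$. Write its inverse as $(\alpha_x,\eta_x)$.

The map $\alpha_x$ is the projection to $\wt S$ followed by an inverse
exponential map, so it is $1$-Lipschitz. The map $\eta_x$ is radial transport
back to the fiber through $x$, followed by the inverse exponential map of the
universal cover of that fiber. Over the disk of radius $r$ in $\wt S$, the
transport is the lift of a smooth map of compact manifolds, which depends
smoothly on $x\in M$. Hence there is a constant $K(r)$, independent of $x$, such
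that $|d\eta_x|\leq K(r)$ on $\{|\alpha_x|\leq r\}$.

Put $r=2Cr_1+C$, and give $TM$ the norm whose square is
\[
\frac{|v|^2}{(2C)^2}+\frac{|w|^2}{(2CK(r))^2}.
\]
A path of length at most $C$ that starts in the image of the ball of radius $r_1$
stays in $\{|\alpha_x|\leq r\}$. Its image under $\tilde e_x^{-1}$ therefore has
length at most $1$ in the new norm, as required.
\end{proof}

\begin{lem}\label{lem:lift}
Let $f$ have compact support in an open ball in $M$. If $f$ is isotopic to the
identity, then the canonical lift $\tilde f$ is isotopic to the identity through
diffeomorphisms that commute with the deck transformations.
\end{lem}

\begin{proof}
Lift an isotopy from the identity to $f$, starting at the identity of $\wt M$.
The lifted diffeomorphisms commute with the deck transformations. The last of
them is $z\tilde f$, for some central deck transformation $z$. If $k\geq1$, then
$z$ is constant in the suppressed parameter and trivial on the boundary, so
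$z=1$. For the surface bundles we also have $z=1$, since an extension of one
centerless group by another is centerless.

It remains to treat a nonpositively curved $M$ with $k=0$ and $z\neq1$. The
function $x\mapsto d(x,zx)$ on $\wt M$ is convex. It is invariant under the deck
group, hence bounded, and so it is constant. Thus $\wt M$ splits isometrically
off a line along which $z$ translates \cite[Theorem~II.6.15]{BH}. The
translations along this line are generated by the vector field
$x\mapsto\exp_x^{-1}(zx)$, which is invariant under the deck group. They give an
equivariant isotopy from $z$ to the identity, and hence one from $z\tilde f$ to
$\tilde f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Represent an element of $\ker i_M$ by $f$, with compact support in a small open
ball $V\subset M$. Take the equivariant isotopy from the identity to $\tilde f$
given by Lemma~\ref{lem:lift}. Since $M$ and the parameter space are compact, it
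moves points of $\wt M$ by at most some constant $C$. Enlarge $C$ so that it also
bounds the diameter of the lifts of $V$. For the system of charts given by
Lemma~\ref{lem:charts}, the hypotheses of Theorem~\ref{thm:controlled} hold.
Hence $[f]$ is a multiple of $3\sigma(M)/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The integer $3\sigma(M)/4$ is even, and $[f_0]$ is not divisible by two. By
Theorem~\ref{thm:inj}, the extension of $f_0$ to $M$ is not smoothly isotopic to
the identity. The Alexander trick in the ball provides a topological isotopy to
the identity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
A closed oriented hyperbolic $4$-manifold is conformally flat, so its signature
is zero. The first assertion follows from Theorems~\ref{thm:main}
and~\ref{thm:inj}.

By a theorem of Deligne and Sullivan, every closed hyperbolic manifold has a
stably parallelizable finite cover \cite{Su}. Let $M'\to M$ be such a cover,
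connected and of degree $d$. It is spin, so it admits an exotic diffeomorphism.
Suppose that $i_M[f]=0$. The proof of Lemma~\ref{lem:lift} does not use the spin
condition, and the isotopy it provides descends to $M'$. There it trivializes the
product of $d$ disjoint copies of $f$, whose class is $i_{M'}(d[f])$. Since
$i_{M'}$ is injective, $d[f]=0$. Thus $i_M\otimes\Q$ is injective.
\end{proof}

\end{document}
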